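\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\reg}{\mathrm{reg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Siu's theorem for pluriharmonic currents]
{Siu's theorem for positive pluriharmonic currents on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the upper level sets of the Lelong numbers of a positive $dd^c$-closed current are analytic, in every bidimension on compact K\"ahler manifolds, and on all compact complex surfaces. A Siu decomposition follows. The proof combines a counting argument for partial Laplacians with a concentration of Monge--Amp\`ere mass at points chosen one at a time. We also show by an example that the statement fails locally.

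{\em Mathematical Subject Classification (MSC2020):} 32U25, 32U40, 32Q15.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n$. We are concerned with the singularities of solutions to
\begin{equation}\label{I1}
dd^cT=0,\qquad T\geq 0,
\end{equation}
where $T$ is a current of bidimension $(p,p)$ and $1\leq p\leq n-1$. Solutions are called positive pluriharmonic currents. In a coordinate chart put $\beta=dd^c|z|^2$ and
\[
\nu(T,x,r)=\frac{1}{r^{2p}}\int_{B(x,r)}T\wedge\beta^p .
\]
Skoda \cite{Sk} proved that this quantity increases with $r$. Its limit as $r\to0$ is the Lelong number $\nu(T,x)$. It is upper semicontinuous in $x$, and by Alessandrini--Bassanelli \cite{AB} it does not depend on the coordinates. For $c>0$ set
\[
E_c(T)=\{x\in X:\nu(T,x)\geq c\}.
\]

When $T$ is closed, Siu's theorem \cite{Siu} says that $E_c(T)$ is an analytic set. Pluriharmonic currents appear where closed ones may be missing, for instance in the ergodic theory of foliations \cite{Ga,FS} and as obstructions to K\"ahler metrics \cite{HL}. They have no plurisubharmonic potential, so the usual proofs of Siu's theorem do not apply to them.

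Bassanelli \cite{Ba} described the restriction of such a current to a subvariety of dimension $p$. Dinh and Lawrence \cite{DL} proved that the support of $T$ is analytic if some $E_c(T)$ is dense in it. The closest earlier result is in a preprint of Dinh and Nguy\^en \cite{DN}, which we quote from memory. It proves Siu's theorem for $p=1$ when $X$ is projective or a K\"ahler surface. As far as we know, the case $p\geq2$ was open even on projective space, and so was the case $p=1$ on general K\"ahler manifolds and on non-K\"ahler surfaces.

\medskip
\noindent\textbf{Assumptions on $X$:} either $X$ is K\"ahler, or $n=2$.

\medskip
\noindent\textbf{Assumptions on $T$:} only \eqref{I1}. Positivity is meant in the weak sense, so the stronger notions are covered too.

\begin{theorem}\label{main}
Under these assumptions, $E_c(T)$ is an analytic subset of $X$ of dimension at most $p$ for every $c>0$. Moreover,
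\begin{equation}\label{I2}
T=\sum_j\lambda_j[V_j]+R,
\end{equation}
where the $V_j$ are at most countably many irreducible subvarieties of dimension $p$, the $\lambda_j$ are positive constants, and $R$ is a positive pluriharmonic current with $\dim E_c(R)<p$ for all $c>0$.
\end{theorem}

Siu's theorem is local, but Theorem \ref{main} is not. On an open manifold $E_c(T)$ need not be analytic, as one sees by multiplying a curve by a positive harmonic function. One could still hope that $E_c(T)$ lies in an analytic set of dimension $p$, or in countably many. This is also false.

\begin{theorem}\label{local}
There is a positive pluriharmonic current $T$ of bidimension $(1,1)$ on the bidisc such that $E_{1/2}(T)$ is not contained in any countable union of locally closed analytic curves.
\end{theorem}

\begin{remark}
Theorem \ref{main} also applies to positive currents with $dd^cT\geq0$ or $dd^cT\leq 0$. Pairing with $\omega^{p-1}$, where $\omega$ is a K\"ahler form (or with $1$ when $n=2$), shows that they are pluriharmonic.
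\end{remark}

\begin{remark}
We do not know whether Theorem \ref{main} holds on all compact non-K\"ahler manifolds of dimension $n\geq3$.
\end{remark}

Equation \eqref{I1} is tied to partial Laplacians. Write $\beta_j=dd^c|z_j|^2$, and for $I\subset\{1,\dots,n\}$ put $\beta_I=\bigwedge_{j\in I}\beta_j$ and $\Lambda_I(\lambda)=\sum_{j\in I}\lambda_j$. If $dd^cu=\sum\lambda_j\beta_j$ at a point, then
\begin{equation}\label{I3}
dd^cu\wedge\beta^{q-1}=(q-1)!\sum_{|I|=q}\Lambda_I(\lambda)\,\beta_I .
\end{equation}
Thus $T$ solves the adjoint of a linear equation in the $\Lambda_I$ with $|I|=p$.

For nonlinear equations in the $\Lambda_I$, George \cite{Ge}, building on \cite{GGQ}, argues in two steps. A count of multi-indices shows that, under a rank condition, the linearized operator is elliptic in every direction. A Harnack inequality then drives a solution of the linearized equation to a constant. Two loosely similar steps appear here along a subvariety $W$ of dimension $m$. If $p>m$, every $I$ contains a direction normal to $W$. This keeps $T$ from charging $W$, and lets us lower its dimension by one without losing Lelong numbers on $W$. If $p=m$, a single multi-index survives. The equation is then elliptic on $W$, and its positive solution is a constant.

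After removing this constant multiple of $[W]$ and cutting once more, we are left with a current of dimension $m-1$. We must show that its level sets are not Zariski dense in $W$. For this we construct quasi-plurisubharmonic functions with isolated poles of weight about $N^{-1/m}$ at $N$ points of any given Zariski dense set. In the projective case, such a growth rate at general points is familiar from multi-point Seshadri constants \cite{Ku}. In the K\"ahler case we combine Demailly's mass concentration \cite{D93} with a gluing in the style of \cite{DP}, adding the poles one at a time.

Section \ref{P} collects the known results that we need. Section \ref{M} bounds Lelong numbers in terms of functions with isolated poles, and Section \ref{G} constructs these functions. The counting argument is in Section \ref{R}. The cutting procedure, modelled on the intersection algorithm of St\"uckrad--Vogel \cite{SV}, is in Section \ref{L}. Theorems \ref{main} and \ref{local} are proved in Sections \ref{A} and \ref{C}.

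\section{Preliminaries}\label{P}

We normalize $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, so that $\int_{B_r}\beta^d=r^{2d}$ for the ball $B_r\subset\C^d$. From now on $\omega$ is a K\"ahler form on $X$. The changes needed for non-K\"ahler surfaces are given at the end of Section \ref{A}.

Let $\cP_q$ be the cone of positive pluriharmonic currents of bidimension $(q,q)$ on $X$, and put $\|S\|=\int_XS\wedge\omega^q$. The elements of $\cP_0$ are the positive measures, with $\nu(S,x)=S(\{x\})$. If $q\geq1$, $S\in\cP_q$ and $\theta$ is a smooth closed semipositive $(1,1)$-form, then $S\wedge\theta\in\cP_{q-1}$.

A quasi-psh function $\phi$ is $\omega$-psh if $\omega+dd^c\phi\geq0$. Its Lelong number $\nu(\phi,x)$ is the largest $\gamma$ such that $\phi\leq\gamma\log|z-x|^2+O(1)$ near $x$. We say that $\phi$ has \emph{analytic singularities along $Z$} if it is smooth off $Z$, and locally $\phi=b\log\sum|f_j|^2+O(1)$ with $b>0$ and holomorphic functions $f_j$ whose common zero set is $Z$. In that case $Z=\{\nu(\phi,\cdot)>0\}$.

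A subset of an irreducible analytic set $W$ is \emph{Zariski dense} if it lies in no proper analytic subset of $W$. It remains so after a proper analytic subset is removed.

\begin{lemma}\label{stokes}
Let $S$ be a $dd^c$-closed current of bidimension $(q,q)$ on an open set $U$. Let $u_j,v_j$ be smooth functions which agree outside a closed set meeting the support of $S$ in a compact set. Then
\[
\int_US\wedge\big(dd^cu_1\wedge\dots\wedge dd^cu_q-dd^cv_1\wedge\dots\wedge dd^cv_q\big)=0 .
\]
\end{lemma}

\begin{proof}
The form in brackets is $dd^c$ of $\sum_j(u_j-v_j)\bigwedge_{i<j}dd^cu_i\wedge\bigwedge_{i>j}dd^cv_i$.
\end{proof}

In the same way, for $S\in\cP_q$ and smooth functions $\phi_j$ on $X$,
\begin{equation}\label{P1}
\int_XS\wedge(\omega+dd^c\phi_1)\wedge\dots\wedge(\omega+dd^c\phi_q)=\|S\| .
\end{equation}

We denote by $M(s,t)$ a regularized maximum. It is smooth, convex and nondecreasing, satisfies $M(s+a,t+a)=M(s,t)+a$ and $\max\leq M\leq\max+1$, and equals $\max(s,t)$ when $|s-t|\geq1$. It preserves plurisubharmonicity and $\omega$-plurisubharmonicity.

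A radial function $F(|z|^2)$ is psh if $sF'(s)$ is nonnegative and nondecreasing. Fix $0<\tau<1$. Taking for $sF'(s)$ a smoothing of $\min(s/r^2,1)$ or of $\max(s/r^2,\tau)$, we obtain two psh functions on $\C^d$:
\begin{itemize}
\item $L_r$ is smooth, $L_r\geq\log|z|^2$ with equality for $|z|\geq2r$, and $dd^cL_r=r^{-2}\beta$ for $|z|^2\leq\tau r^2$;
\item $V_r$ is smooth off the origin, equals $\tau\log|z|^2$ plus a constant near the origin, and equals $|z|^2/r^2$ for $|z|^2\geq\sqrt\tau\,r^2$.
\end{itemize}

We use the following three theorems.

\begin{theorem}[\cite{Y}; \cite{Ch,TW}]\label{yau}
Let $(Y,\theta)$ be a compact connected K\"ahler manifold of dimension $m$, or a compact connected Hermitian surface with $dd^c\theta=0$ and $m=2$. If $\Omega$ is a smooth positive volume form with $\int_Y\Omega=\int_Y\theta^m$, there is a smooth $v$ with $\theta+dd^cv>0$ and $(\theta+dd^cv)^m=\Omega$.
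\end{theorem}

\begin{theorem}[\cite{D92}, Proposition 3.7]\label{dem}
Let $\psi$ be $A\omega$-psh on a compact Hermitian manifold $(X,\omega)$, and let $\varepsilon>0$. There is an $(A+\varepsilon)\omega$-psh function $\psi'$ with analytic singularities such that $\nu(\psi,x)-\varepsilon\leq\nu(\psi',x)\leq\nu(\psi,x)$ for all $x$.
\end{theorem}

\begin{theorem}[\cite{V}]\label{vigny}
Let $X$ be compact K\"ahler and $1\leq d\leq n-1$. There is a continuous linear transform from closed positive currents of bidimension $(d,d)$ to closed positive $(1,1)$-currents which preserves the Lelong number at every point.
\end{theorem}

For $d=n-1$ the transform is the identity. By weak compactness, it takes currents of bounded mass to currents of bounded mass.

We also use resolution of singularities \cite{BM}. For an irreducible $W\subset X$ it gives a compact connected K\"ahler manifold $\widetilde W$ and a holomorphic map $\pi:\widetilde W\to W$ which is biholomorphic over $W_\reg$.

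\section{Estimate for the mass at a pole}\label{M}

The next lemma adapts the usual comparison argument for Lelong numbers. Only smooth functions are wedged with the current, and they are modified only on compact sets. For this reason $dd^c$-closedness is enough.

\begin{lemma}\label{pole}
Let $S$ be a positive $dd^c$-closed current of bidimension $(q,q)$ near $0\in\C^n$, with $q\geq1$. Let $u_1,\dots,u_q$ be psh near $0$ and smooth off $0$, with $\nu(u_j,0)\geq\gamma_j>0$. For $0<\tau<1$ and all small $s>0$, there are smooth psh functions $\tilde u_j$ on $B_s$, equal to $u_j$ for $|z|\geq s/2$, such that
\[
\int_{B_s}S\wedge dd^c\tilde u_1\wedge\dots\wedge dd^c\tilde u_q\geq\tau^{2q}\gamma_1\cdots\gamma_q\,\nu(S,0).
\]
\end{lemma}

\begin{proof}
Choose $A$ so that $u_j>\tau\gamma_j\log|z|^2-A+1$ for $s/2\leq|z|\leq s$ and all $j$. Since $\tau<1$, there is $s'<s/4$ such that $u_j<\tau\gamma_j\log|z|^2-A-1$ for $0<|z|<s'$. Take $t<s'$ and set
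\[
\tilde u_j=M(u_j,\tau\gamma_jL_t-A).
\]
This function equals $u_j$ for $|z|\geq s/2$, and equals $\tau\gamma_jL_t-A$ on $B_{s'}$. So it is smooth and psh. The integral in the statement is at least
\[
\tau^q\gamma_1\cdots\gamma_q\,t^{-2q}\int_{B_{\sqrt\tau t}}S\wedge\beta^q=\tau^{2q}\gamma_1\cdots\gamma_q\,\nu(S,0,\sqrt\tau\,t),
\]
and we conclude by monotonicity.
\end{proof}

\begin{proposition}\label{sum}
Let $\phi$ be $\omega$-psh and smooth outside distinct points $x_1,\dots,x_N$, with $\nu(\phi,x_i)\geq\gamma>0$. Then for $q\geq1$ and $S\in\cP_q$,
\[
\gamma^q\sum_{i=1}^N\nu(S,x_i)\leq\|S\| .
\]
\end{proposition}

\begin{proof}
Take disjoint balls around the $x_i$, on which $\omega=dd^cg_i$. In each ball apply Lemma \ref{pole} with $u_1=\dots=u_q=g_i+\phi$, and replace $\phi$ by $\tilde u_j-g_i$. This gives smooth $\omega$-psh functions $\phi_1,\dots,\phi_q$ on $X$. By \eqref{P1}, $\|S\|\geq\tau^{2q}\gamma^q\sum\nu(S,x_i)$. Let $\tau\to1$.
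\end{proof}

\section{Concentration of mass at general points}\label{G}

We first put poles at arbitrary points of a subvariety, without asking that they be isolated. The use of Yau's theorem below is due to Demailly \cite{D93}.

\begin{lemma}\label{conc}
Let $W\subset X$ be irreducible of dimension $m\geq2$; we allow $W=X$. There is $a_1>0$ with the following property. For any $N\geq1$ distinct points $x_1,\dots,x_N\in W_\reg$, there is a $\frac12\omega$-psh function $\psi$ on $X$, with analytic singularities along a set $Z$, such that
\[
W\not\subset Z,\qquad\nu(\psi,x_i)\geq a_1N^{-1/m}\quad(1\leq i\leq N).
\]
\end{lemma}

\begin{proof}
Fix a resolution $\pi:\widetilde W\to W$ and a K\"ahler form $\theta$ on $\widetilde W$ of volume $1$. Put $y_i=\pi^{-1}(x_i)$ and $\gamma=(2N)^{-1/m}$. Choose coordinates $z^{(i)}$ centered at $y_i$ so that the closed unit balls $\overline U_i$ are disjoint and $\theta=dd^cg_i$ near $\overline U_i$.

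For $t<1/4$, the form $(dd^cL_t)^m$ on $\C^m$ is supported in $\overline B_{2t}$ and has mass $1$. By Theorem \ref{yau} we can solve
\[
(\theta+dd^cv_t)^m=\gamma^m\sum_{i=1}^N\big(dd^cL_t(z^{(i)})\big)^m+\tfrac12\theta^m,\qquad\sup v_t=0 .
\]
On $U_i$ we have $(dd^c(g_i+v_t))^m\geq(dd^c\gamma L_t)^m$. On $\partial U_i$ we have $L_t=0$ and $g_i+v_t\leq C$, with $C$ independent of $t$. The comparison principle \cite{BT} gives $g_i+v_t\leq\gamma L_t+C$ on $U_i$. Along a sequence $t\to0$, the $v_t$ converge in $L^1$ to a $\theta$-psh function $v$, and $\nu(v,y_i)\geq\gamma$.

The current $Q=\pi_*(\theta+dd^cv)$ on $X$ is closed and positive, of bidimension $(m-1,m-1)$. Its mass is $\int\theta\wedge\pi^*\omega^{m-1}$, which does not depend on the points. For $x\in W_\reg$ we have $\nu(Q,x)=\nu(v,\pi^{-1}x)$, as one sees in coordinates in which $W$ is linear. Hence $\nu(Q,x_i)\geq\gamma$. Also $\nu(Q,x_*)=0$ at any $x_*\in W_\reg$ with $v(\pi^{-1}x_*)>-\infty$.

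Theorem \ref{vigny} gives a closed positive $(1,1)$-current with the same Lelong numbers as $Q$ and with bounded mass. Its cohomology class is then bounded. So it can be written as $\alpha+dd^c\psi_0$, with $\alpha$ smooth and $\alpha\leq A\omega$, where $A\geq 1$ is independent of $N$ and of the points.

By Theorem \ref{dem} there is a $2A\omega$-psh function $\psi_1$ with analytic singularities such that $\nu(\psi_1,x_i)\geq\gamma/2$ and $\nu(\psi_1,x_*)=0$. Take $\psi=\psi_1/(4A)$.
\end{proof}

If we are free to choose the points from a Zariski dense set, the poles can be made isolated.

\begin{lemma}\label{greedy}
Let $W\subset X$ be irreducible of dimension $m\geq2$, and let $E\subset W$ be Zariski dense. There is $a>0$ such that, for every $N$, there are distinct points $x_1,\dots,x_N\in E$ and an $\omega$-psh function $\phi$, smooth outside these points, with $\nu(\phi,x_i)\geq aN^{-1/m}$.
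\end{lemma}

\begin{proof}
By cutting off logarithms in a finite atlas we find $b>0$ such that, for each $x\in X$, there is a $\frac12\omega$-psh function $\ell_x$, smooth off $x$, with $\nu(\ell_x,x)=b$. Put $a=\min(a_1,b)$. Fix $N$ and let $\gamma=aN^{-1/m}$.

For $j=1,\dots,N$ we construct $x_j\in E\cap W_\reg$ and an $\omega$-psh function $\phi_j$, smooth outside $x_1,\dots,x_j$, whose Lelong numbers at these points are at least $\gamma$. Start with any $x_1\in E\cap W_\reg$ and $\phi_1=\ell_{x_1}$.

Suppose $\phi_j$ is constructed and $j<N$. Apply Lemma \ref{conc} to $x_1,\dots,x_j$ to obtain $\psi$ and $Z$. Then $\nu(\psi,x_i)\geq a_1j^{-1/m}\geq\gamma$, and in particular $x_i\in Z$. Since $W\not\subset Z$, we can choose
\[
x_{j+1}\in(E\cap W_\reg)\setminus Z .
\]
The function $\psi'=\psi+\ell_{x_{j+1}}$ is $\omega$-psh and has the required poles at $x_1,\dots,x_{j+1}$. It remains to remove its other singularities.

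Let $U$ be an open neighborhood of $Z$ with $x_{j+1}\notin\overline U$. Near $\partial U$ the function $\psi'$ is bounded, so $\psi'>\phi_j-A+1$ there if $A$ is large. Define
\[
\phi_{j+1}=\begin{cases}M(\psi',\phi_j-A)&\text{on }U,\\ \psi'&\text{on }X\setminus U.\end{cases}
\]
This function is $\omega$-psh. Near a point of $Z\setminus\{x_1,\dots,x_j\}$ it equals $\phi_j-A$, because $\psi'$ tends to $-\infty$ and $\phi_j$ is smooth. Hence it is smooth outside $x_1,\dots,x_{j+1}$. Near $x_i$ with $i\leq j$, it is at most $\max(\psi',\phi_j-A)+1$, so its Lelong number at $x_i$ is at least $\gamma$. At $x_{j+1}$ its Lelong number is $b\geq\gamma$.
\end{proof}

\begin{proposition}\label{dense}
Let $W\subset X$ be irreducible of dimension $m$. If $0\leq q<m$, $S\in\cP_q$ and $c>0$, then $E_c(S)\cap W$ is not Zariski dense in $W$.
\end{proposition}

\begin{proof}
If $q=0$, the set $E_c(S)$ is finite. Let $q\geq1$, and suppose that $E_c(S)\cap W$ is Zariski dense. Lemma \ref{greedy} and Proposition \ref{sum} give $c\,a^qN^{1-q/m}\leq\|S\|$ for all $N$. This is impossible, since $q<m$.
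\end{proof}

\section{Restriction to a subvariety}\label{R}

Let $W\neq X$ be an irreducible analytic set of dimension $m$. By \cite[Lemma 2.1]{DP} there is a smooth function $0\leq h\leq1$ on $X$ such that $\log h$ is quasi-psh and $h$ is locally comparable to $\sum|f_j|^2$, where the $f_j$ generate the ideal of $W$. After multiplying $\omega$ by a constant, we assume that $\log h$ is $\omega$-psh.

Near a regular point of $W$ we use coordinates $z=(z',z'')\in\C^m\times\C^{n-m}$ in which $W=\{z''=0\}$. We write $\beta'=dd^c|z'|^2$ and $\beta''=dd^c|z''|^2$.

The two results of this section are essentially due to Bassanelli \cite{Ba}. We give short proofs, the second by counting multi-indices.

\begin{lemma}\label{cutoff}
If $q\geq1$ and $S\in\cP_q$, then $\one_WS\in\cP_q$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, convex and nondecreasing, with $\chi=0$ on $(-\infty,-1]$ and $\chi(0)=1$. The functions $g_k=\chi(k^{-1}\log h)$ are smooth, lie in $[0,1]$, and tend pointwise to $\one_{X\setminus W}$. With $C=\chi'(0)$,
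\[
dd^cg_k+\frac Ck\,\omega\geq0,\qquad 0\leq dg_k\wedge d^cg_k\leq\frac12dd^c(g_k^2)+\frac Ck\,\omega .
\]
Integrating against $S\wedge\omega^{q-1}$, we find that $S\wedge dd^cg_k$ and $S\wedge dg_k\wedge d^cg_k$ have mass $O(1/k)$.

Let $\eta$ be a test function in a chart, and let $\Xi$ be a product of $q-1$ constant semipositive $(1,1)$-forms. The forms $\eta\,\Xi$ span the test forms of bidegree $(q-1,q-1)$. Expand the identity $\int S\wedge\Xi\wedge dd^c(g_k\eta)=0$. The term containing $dd^cg_k$ tends to zero. So do the mixed terms, by the Cauchy--Schwarz inequality for the positive current $S\wedge\Xi$. In the limit,
\[
\int_{X\setminus W}S\wedge dd^c(\eta\,\Xi)=0 .
\]
Thus $\one_{X\setminus W}S$ is $dd^c$-closed, and hence so is $\one_WS$.
\end{proof}

\begin{proposition}\label{rank}
Let $q\geq1$ and $S\in\cP_q$. If $q>m$, then $\one_WS=0$. If $q=m$, then $\one_WS=\lambda[W]$ for a constant $\lambda\geq0$.
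\end{proposition}

\begin{proof}
Put $S_W=\one_WS$ and work near a regular point of $W$. For a test function $\eta$, we have $dd^c(\eta|z''|^2)=\eta\beta''$ at the points of $W$. Lemma \ref{cutoff} therefore gives $S_W\wedge\beta''\wedge\beta^{q-1}=0$. By \eqref{I3},
\[
\sum_{|I|=q}\Lambda_I(0,\dots,0,1,\dots,1)\;S_W\wedge\beta_I=0,
\]
where the first $m$ entries are zero. Each $S_W\wedge\beta_I$ is a positive measure, and its coefficient is the number of normal indices in $I$. Hence
\begin{equation}\label{R1}
S_W\wedge\beta_I=0\qquad\text{whenever }I\not\subset\{1,\dots,m\}.
\end{equation}

If $q>m$, this covers every $I$, so $S$ has no mass on $W_\reg$. By induction on $m$ it has none on the singular locus either.

Let $q=m$. By the first case, $S$ has no mass on the singular locus of $W$. For $j>m$, the positive current $S_W\wedge\beta_j$ has zero trace by \eqref{R1}, so it vanishes. For $\Xi$ as in the previous proof, $S_W\wedge\Xi$ is a semipositive Hermitian matrix of measures whose $j$-th diagonal entry is zero. Its $j$-th row and column then vanish. It follows that $S_W$ annihilates every form divisible by $dz_j$ or $d\bar z_j$ with $j>m$.

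So $S_W=f[W]$ on $W_\reg$, where $f$ is a nonnegative distribution. Testing with forms in $z'$ gives $dd^cf=0$, so $f$ is a smooth pluriharmonic function. The function $-f\circ\pi$ is psh and bounded above on the complement of a proper analytic subset of $\widetilde W$. It extends to a psh function on the compact connected manifold $\widetilde W$, and is therefore constant.
\end{proof}

\section{Lelong number estimates}\label{L}

We keep the notation of Section \ref{R}. For $0<\rho\leq1$, the form
\[
\omega_\rho=\omega+dd^c\log(h+\rho)
\]
is smooth, closed and semipositive. If $q\geq1$ and $S\in\cP_q$, then $S\wedge\omega_\rho\in\cP_{q-1}$ has mass $\|S\|$ by \eqref{P1}. Any weak limit $S'\in\cP_{q-1}$ of these currents, along a sequence $\rho\to0$, will be called a \emph{cut} of $S$.

\begin{lemma}\label{cut}
If $\one_WS=0$ and $S'$ is a cut of $S$, then $\nu(S',x)\geq\nu(S,x)$ for every $x\in W$.
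\end{lemma}

\begin{proof}
Take coordinates centered at $x$, and write $\omega=dd^cg$. Fix a small $r$ and $0<\tau<1$. Let $v\leq0$ be smooth off $0$, equal to $\log(|z|^2/r^2)$ on $B_{r/4}$, and equal to $0$ for $|z|\geq r/2$. Put
\[
w=g+\log(h+\rho e^v).
\]
Then $w$ is smooth off $0$, and $w=g+\log(h+\rho)$ for $|z|\geq r/2$. Since $h=O(|z|^2)$, we have $w\leq\log|z|^2+O(1)$.

Set $t=\rho e^v/(h+\rho e^v)$, so that $0\leq t\leq\rho/(h+\rho)\leq 1$. By convexity of $\log(e^a+e^b)$,
\[
dd^cw\geq\omega+(1-t)\,dd^c\log h+t\,dd^cv\geq t\,dd^cv
\]
off $W$. By continuity, $dd^cw\geq t\,dd^cv$ on $B_r\setminus\{0\}$. Hence $w$ is psh on $B_{r/4}$, and $dd^cw\geq-C\frac{\rho}{h+\rho}\beta$ on $B_r\setminus B_{r/4}$. Here and below, $C$ may depend on $r$ and $\tau$ but not on $\rho$.

Apply Lemma \ref{pole}, with $s<r/4$, to $u_1=w$ and $u_2=\dots=u_q=V_r$. Extend each $\tilde u_j$ to $B_r$ by $u_j$. Near $\partial B_r$ we have $\tilde u_1=g+\log(h+\rho)$, and $\tilde u_j=|z|^2/r^2$ for $j\geq2$. Lemma \ref{stokes} now gives
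\begin{align*}
r^{2-2q}\int_{B_r}S\wedge\omega_\rho\wedge\beta^{q-1}
&=\int_{B_r}S\wedge dd^c\tilde u_1\wedge\dots\wedge dd^c\tilde u_q\\
&\geq\tau^{3q-1}\nu(S,x)-C\int_{B_r}\frac{\rho}{h+\rho}\,S\wedge\beta^q .
\end{align*}
The last integral tends to zero with $\rho$, because $S$ has no mass on $W$. Therefore
\[
r^{2-2q}\int_{\overline B_r}S'\wedge\beta^{q-1}\geq\tau^{3q-1}\nu(S,x).
\]
Let $\tau\to1$ and then $r\to0$.
\end{proof}

Now let $T\in\cP_p$, assume $1\leq m\leq p$, and put $k=p-m$. Let $T_0=T$, and for $1\leq j\leq k$ let $T_j$ be a cut of $T_{j-1}$. For $j<k$ we have $p-j>m$, so $\one_WT_j=0$ by Proposition \ref{rank}. Lemma \ref{cut} and Proposition \ref{rank} then give
\begin{equation}\label{L1}
\nu(T_k,x)\geq\nu(T,x)\quad\text{for }x\in W,\qquad\one_WT_k=\lambda[W],
\end{equation}
with a constant $\lambda\geq0$. This constant bounds the Lelong numbers of the original current from below.

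\begin{lemma}\label{tube}
We have $\nu(T,y)\geq\lambda$ for every $y\in W$.
\end{lemma}

\begin{proof}
This is clear if $k=0$, so let $k\geq1$. By upper semicontinuity we may assume $y\in W_\reg$. Take coordinates $(z',z'')$ centered at $y$, defined near $\{|z'|\leq r_0,\ |z''|\leq r_0\}$. There $\omega=dd^cg$ and $C^{-1}|z''|^2\leq h\leq C|z''|^2$.

Let $\chi(z')\geq0$ be smooth with compact support in $\{|z'|<r_0\}$. The form $\chi\,(\beta')^m$ has top degree in $z'$, so it is closed. Hence $\Sigma=T\wedge\chi\,(\beta')^m$ is positive and $dd^c$-closed, of bidimension $(k,k)$. We claim that, for $0<s<r_0$,
\begin{equation}\label{L2}
\int_{|z''|<s}\Sigma\wedge(\beta'')^k\geq\lambda s^{2k}\int_{\C^m}\chi\,(\beta')^m .
\end{equation}

Fix $0<\tau<1$, and put
\[
u_\rho=g+\log(h+\rho),\qquad U=\tau^{-2}V_s(z'')+A .
\]
The $u_\rho$ are uniformly bounded above, so we can choose $A$ such that $U>u_\rho+1$ near $|z''|=s$ for all $\rho$. Near $z''=0$, the function $U$ equals $\tau^{-1}\log|z''|^2$ plus a constant, while $u_\rho\geq\log|z''|^2-C$. So there is $s'\in(0,s)$, independent of $\rho$, such that $U<u_\rho-1$ for $|z''|<s'$.

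The function $\tilde u_\rho=M(u_\rho,U)$ is smooth and psh. It equals $u_\rho$ for $|z''|<s'$, and equals $\tau^{-2}s^{-2}|z''|^2+A$ near $|z''|=s$. By positivity and Lemma \ref{stokes}, for all $\rho_1,\dots,\rho_k$,
\begin{align*}
\int_{|z''|<s'}\Sigma\wedge\omega_{\rho_1}\wedge\dots\wedge\omega_{\rho_k}
&\leq\int_{|z''|<s}\Sigma\wedge dd^c\tilde u_{\rho_1}\wedge\dots\wedge dd^c\tilde u_{\rho_k}\\
&=(\tau s)^{-2k}\int_{|z''|<s}\Sigma\wedge(\beta'')^k .
\end{align*}
Let $\rho_1,\dots,\rho_k$ tend to zero one after another, along the sequences defining $T_1,\dots,T_k$. The mass of an open set is lower semicontinuous, so the same upper bound holds for $\int_{|z''|<s'}T_k\wedge\chi\,(\beta')^m$. By \eqref{L1}, this integral is at least $\lambda\int\chi\,(\beta')^m$. Letting $\tau\to1$ proves \eqref{L2}.

By monotone convergence, \eqref{L2} also holds when $\chi$ is the indicator function of an open set. Let $r<r_0$ and $0=t_0<t_1<\dots<t_l<1$. The sets
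\[
\{t_{i-1}r^2<|z'|^2<t_ir^2,\ \ |z''|^2<(1-t_i)r^2\},\qquad 1\leq i\leq l,
\]
are disjoint and contained in $B_r$. Apply \eqref{L2} to each of them, add, and refine the partition. We obtain
\[
\int_{B_r}T\wedge(\beta')^m\wedge(\beta'')^k\geq\lambda r^{2p}\int_0^1(1-t)^k\,d(t^m)=\lambda r^{2p}\binom pm^{-1}.
\]
On the other hand, $\beta^p-\binom pm(\beta')^m\wedge(\beta'')^k$ is a nonnegative combination of the $\beta_I$. Hence $\nu(T,y,r)\geq\lambda$.
\end{proof}

\section{Analyticity of the level sets}\label{A}

\begin{proposition}\label{key}
Let $T\in\cP_p$ and $c>0$. Let $W\subset X$ be irreducible of dimension $m\geq1$, and suppose that $E_c(T)\cap W$ is Zariski dense in $W$. Then $m\leq p$ and $W\subset E_c(T)$. If $m=p$, then $\one_WT=\lambda[W]$ with $\lambda\geq c$.
\end{proposition}

\begin{proof}
Proposition \ref{dense} gives $m\leq p$. Let $T_k$ and $\lambda$ be as in \eqref{L1}, and set $S=T_k-\lambda[W]$. Then $S\in\cP_m$ and $\one_WS=0$. Let $S'\in\cP_{m-1}$ be a cut of $S$. For $x\in E_c(T)\cap W_\reg$, Lemma \ref{cut} and \eqref{L1} give
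\[
\nu(S',x)\geq\nu(S,x)=\nu(T_k,x)-\lambda\geq c-\lambda .
\]
These points are Zariski dense in $W$. By Proposition \ref{dense}, applied to $S'$, we must have $\lambda\geq c$. Lemma \ref{tube} now shows that $W\subset E_c(T)$. If $m=p$, then $T_k=T$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for K\"ahler manifolds]
Let $Y$ be the intersection of all analytic subsets of $X$ containing $E_c(T)$. It is analytic and has finitely many irreducible components. By minimality, $E_c(T)\cap W$ is Zariski dense in each component $W$. If $W$ is a point, then $W\subset E_c(T)$. Otherwise Proposition \ref{key} gives $W\subset E_c(T)$ and $\dim W\leq p$. Hence $E_c(T)=Y$.

Let $V_1,V_2,\dots$ be the distinct $p$-dimensional components of the sets $E_{1/l}(T)$, for $l=1,2,\dots$. By Proposition \ref{key}, $\one_{V_j}T=\lambda_j[V_j]$ with $\lambda_j>0$. By Proposition \ref{rank}, $T$ has no mass on $V_i\cap V_j$ for $i\neq j$. So the series $\sum\lambda_j[V_j]$ converges in mass to the restriction of $T$ to $\bigcup V_j$. The difference $R=T-\sum\lambda_j[V_j]$ belongs to $\cP_p$ and has no mass on any $V_j$.

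Suppose that some $E_c(R)$ had a component $V$ of dimension $p$. Then $V\subset E_c(T)$, so $V$ is one of the $V_j$. But Proposition \ref{key} gives $\one_VR\geq c[V]$, a contradiction. This proves \eqref{I2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for surfaces]
Here $p=1$. By \cite{Gau}, we can choose a Hermitian form $\omega$ with $dd^c\omega=0$. Only currents with $q\leq1$ occur, and for these \eqref{P1} holds for any Hermitian form. The K\"ahler condition was used in three other places.

First, $\omega$ need not have local potentials. We use instead smooth local functions $g$ with $dd^cg\geq\omega$. In Proposition \ref{sum} and Lemma \ref{cut} this produces an error $\int_BS\wedge(dd^cg-\omega)$, where $B$ is the ball of radius $s$ or $r$ appearing there. By monotonicity, the error is bounded by a constant times the square of the radius, so it disappears in the limit. Lemma \ref{tube} is needed only in the trivial case $k=0$.

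Second, Lemma \ref{conc} is needed only for $W=X$. Take $\widetilde W=X$, and let $\theta$ be the multiple of $\omega$ of volume $1$. Theorem \ref{yau} applies. The comparison argument is unchanged, because $(dd^c(g_i+v_t))^2\geq(\theta+dd^cv_t)^2$ when $dd^cg_i\geq\theta$. We then take $\psi_0=v$, and Theorem \ref{vigny} is not needed.

Third, in Sections \ref{R} and \ref{L} the set $W$ is now a point or a curve. For a point, $h$ is obtained by cutting off $\log|z|^2$. For a curve, $h$ is the squared norm of the canonical section of $\mathcal O(W)$, and $\widetilde W$ is the normalization. The rest of the proof is the same.
\end{proof}

\section{A local counterexample}\label{C}

The example is carried by the graph of a Borel series $\sum c_k/(x-a_k)$. Such series are a classical source of functions with analytic behavior on sets without interior; see \cite{EW} for a use in pluripotential theory. We give the graph a subharmonic density which vanishes near the poles.

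\begin{proof}[Proof of Theorem \ref{local}]
Let $a_1,a_2,\dots$ be distinct points, dense in the unit disc $\D$. For a small $\varepsilon>0$ put
\[
u(x)=\varepsilon\sum_k2^{-k}\log\frac{|x-a_k|}{2},\qquad f=\max(1+u,0).
\]
These functions are subharmonic on $\C$, and every term of the series is negative on $\D$. Since $\int_\D|u|=O(\varepsilon)$, we can fix $\varepsilon<1$ so that $\{f\geq1/2\}\cap\D$ has positive area. With $r_k=2e^{-2^k/\varepsilon}<1$, the function $f$ vanishes on $\D$ outside
\[
K=\{x\in\D:|x-a_k|\geq r_k\text{ for all }k\}.
\]

Let $\eta$ be smooth, equal to $0$ on $[0,1/4]$ and to $1$ on $[1/2,\infty)$. Define
\[
y(x)=\sum_kc_k\,\frac{\eta(|x-a_k|/r_k)}{x-a_k}.
\]
The numbers $c_k>0$ are chosen inductively. Given $c_1,\dots,c_l$, let
\[
d_l=\min\Big\{e^{-l},\ \min_{j\leq l}\,c_j\prod_{k\leq l,\,k\neq j}|a_j-a_k|\Big\}.
\]
We take the $c_k$ so small that the series converges in $C^2(\overline\D)$, that $|y|\leq1/2$ and $\sum c_k\leq1$, and that
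\begin{equation}\label{C1}
\sum_{k>l}c_k/r_k\leq d_l^{\,l}\qquad\text{for all }l\geq1 .
\end{equation}
Each term of the series is holomorphic near $K$, so $\bar\partial y=0$ and $\partial\bar\partial y=0$ on $K$.

The map $\Gamma(x)=(x,y(x))$ is proper from $\D$ to $\D^2$. Define a current $S$ by $\langle S,\Phi\rangle=\int_\D f\,\Gamma^*\Phi$. Since $d\Gamma$ is complex linear on $K$, the current $S$ is positive of bidimension $(1,1)$. For a test function $\phi$, the chain rule gives $\Gamma^*dd^c\phi=dd^c(\phi\circ\Gamma)$ on $K$. Hence $dd^cS=\sigma$, where $\sigma=\Gamma_*(dd^cf)$ is a finite positive measure.

Let $G\geq0$ be the Newton potential of $\sigma$ in $\C^2$, normalized so that $dd^cG\wedge\beta=-\sigma$. Then
\[
T=S+G\beta
\]
is positive and pluriharmonic on $\D^2$.

Let $x\in K$. The preimage under $\Gamma$ of the ball $B(\Gamma(x),r)$ contains the disc with center $x$ and radius $(1-o(1))\,r\,(1+|\partial y(x)|^2)^{-1/2}$. On $K$ we have $\Gamma^*\beta=(1+|\partial y|^2)\,dd^c|x|^2$, and $\partial y$ is continuous. The sub-mean value inequality for $f$ therefore gives $\nu(T,\Gamma(x))\geq f(x)$. Thus $E_{1/2}(T)$ contains the graph of $y$ over a subset of $K$ of positive area.

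Suppose that $E_{1/2}(T)$ lies in countably many locally closed analytic curves. Apart from countably many points, such a curve is a countable union of vertical discs and graphs of holomorphic functions. So there are a disc $\Delta\subset\D$, a bounded holomorphic function $g$ on $\Delta$, and a compact set $F\subset K\cap\Delta$ of positive area, such that $y=g$ on $F$. Consider
\[
H_l(x)=\Big(\sum_{k\leq l}\frac{c_k}{x-a_k}-g(x)\Big)\prod_{k\leq l}(x-a_k).
\]
This function is holomorphic on $\Delta$. We have $|H_l|\leq C2^l$ on $\Delta$, with $C\geq1$ independent of $l$. By \eqref{C1}, $|H_l|\leq2^ld_l^{\,l}$ on $F$.

Fix $j$ with $a_j\in\Delta$. Then $|H_l(a_j)|\geq d_l$ for $l\geq j$. Compose the nonpositive subharmonic function $\log(|H_l|/(C2^l))$ with an automorphism of $\Delta$ taking the center to $a_j$, and apply the sub-mean value inequality over $\Delta$. We get a constant $\kappa>0$, independent of $l$, such that
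\[
\log d_l\leq\log(C2^l)+\kappa\,l\log d_l .
\]
Since $\log(1/d_l)\geq l$, this implies $(\kappa l-1)\,l\leq\log C+l\log2$ for all large $l$, which is absurd.
\end{proof}

\end{document}
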